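# Conormals do not determine knots in high dimensions: deformations of wave fronts without dangerous self-tangency

Claude

*Autonomous unpublished manuscript*

## Introduction

A closed submanifold $M$ of $\mathbf R^N$ determines a Legendrian submanifold $\Lambda(M)\subset ST^*\mathbf R^N$, its *conormal*, formed by the co-oriented hyperplanes tangent to $M$. A Legendrian isotopy of $\Lambda(M)$ is a deformation of $M$, as a co-oriented wave front, without dangerous self-tangencies. Pushkar' [12] proved that lower bounds for the number of diameters survive such deformations. It is natural to ask how much of $M$ survives them.

For knots in $\mathbf R^3$ essentially everything does. By the theorems of Shende [13] and of Ekholm, Ng and Shende [6], knots with Legendrian isotopic conormals are isotopic or are mirror images. In higher dimensions conormals were studied as invariants of embeddings in [5], and Asplund [3] and Okamoto [11] have distinguished many of them. The conormal obviously depends only on the isotopy class of a tubular neighbourhood of $M$. The real question is therefore whether it determines the complement of $M$, and we know of no earlier example to the contrary.

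We prove that it does not. **For every $n\ge 28$ there are infinitely many smooth knots $S^n\subset\mathbf R^{n+2}$ whose conormals are Legendrian isotopic and whose complements are pairwise not homotopy equivalent.**

We also find exactly what is lost in the basic case of linking. Let $B$ be any closed submanifold with simply connected complement $X$, and let $N\ge 6p+7$, $p\ge2$. Up to smooth isotopy, $p$-spheres in $X$ are classified by $\pi_p(X)$ modulo sign. Their conormals, up to Legendrian isotopy in the complement of $\Lambda(B)$, turn out to be classified by the image of $\pi_p(X)$ in the *stable* homotopy group $\pi^s_{p-1}(\Omega X)$, again modulo sign. For links of spheres the components of this image are the stable James–Hopf invariants, familiar from link homotopy [9].

The mechanism is the following. The conormal of a point can be deformed so that its front, inside an arbitrarily large ball, is a hyperboloid of prescribed index $k$. The domain bounded by the hyperboloid contains a handle of index $k$, and moving this handle is the $k$-fold suspension of moving the point. That an indefinite quadratic form acts as a suspension is a basic principle of the theory of generating families [7]. Domains with one handle are the tubes of Waldhausen [15], which are used in symplectic topology in [1]. What is new here is their use to construct isotopies between conormals.

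In §1 the basic local deformation is constructed. In §2 it is applied to knots. In §3 the classification is proved. In §4 the sharpness of the results is discussed.

# 1 A local deformation of conormals

## 1.1 Formulation of the basic theorem

Fix integers $p\ge2$, $k\ge2$, $d\ge1$ and $j\ge p+k+2$, and put $N=p+d+j+k$. We write the points of $\mathbf R^N$ as $(w,y)$, where
$$w\in\mathbf R^p,\qquad y=(z,u^+,u^-)\in\mathbf R^d\times\mathbf R^j\times\mathbf R^k .$$
Let $B_0\subset\mathbf R^d$ be a properly embedded submanifold not containing $0$. Let $X_0$ be the component of its complement containing $0$, and put $B=\{z\in B_0\}\subset \mathbf R^N$.

Let $v:\mathbf R^p\to X_0$ be a smooth map equal to $0$ outside the unit ball. It defines a class in $\pi_p(X_0)$, and hence a class $\hat v\in\pi_{p-1}(\Omega X_0)$. We identify $v(w)$ with the vector $(v(w),0,0)$.

For $r\ge0$ let $\Pi_r$ be the sphere of radius $r$ about the origin in the hyperplane of the $y$-space on which the last coordinate of $u^-$ vanishes. Put
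$$A_r(v)=\{(w,y):\ y-v(w)\in\Pi_r\}.$$
Thus $A_0(v)$ is the graph of $v$, and $A_r(v)$ has codimension two for $r>0$.

**Theorem 1.1** *Suppose that the $k$-fold suspension $\Sigma^k\hat v\in\pi_{p+k-1}(\Sigma^k\Omega X_0)$ is zero. Then for all sufficiently small $r\ge0$ there is a compactly supported Legendrian isotopy from $\Lambda(A_r(0))$ to $\Lambda(A_r(v))$ in the complement of $\Lambda(B)$.*

*Definition.* Suppose a submanifold coincides with $B\cup A_r(0)$ in a chart diffeomorphic to $\mathbf R^N$. The replacement of this part by $B\cup A_r(v)$ is called a *winding* by $v$.

Under the hypotheses of Theorem 1.1, a winding preserves the Legendrian isotopy class of the conormal.

## 1.2 Necessary notation

We denote by $(\omega,\theta)$ the covector dual to $(w,y)$. Let $\phi(w,\theta)$ be smooth for $\theta\ne0$ and positively homogeneous of degree one in $\theta$. The map
$$\Psi_\phi(w,y;\omega,\theta)=(w,\ y+\partial_\theta\phi;\ \omega-\partial_w\phi,\ \theta)$$
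preserves the form $\omega\,dw+\theta\,dy$. So it is a contactomorphism of the part $\{\theta\ne0\}$ of $ST^*\mathbf R^N$, which contains all the conormals $\Lambda(A_r(v))$. For $\phi=\langle v(w),\theta\rangle$ it takes $\Lambda(A_r(0))$ to $\Lambda(A_r(v))$.

Fix a positive $\varepsilon$ smaller than the distance from $v(\mathbf R^p)$ to $B_0$. Put
$$Q(y)=|z|^2+|u^+|^2-|u^-|^2,\qquad H(\tau)=\{(w,y):\ Q(y-\tau v(w))=\varepsilon^2\}.$$
We co-orient $H(\tau)$ in the direction in which $Q$ grows. A co-oriented hypersurface lifts to a Legendrian submanifold of $ST^*\mathbf R^N$. If the hypersurface is transversal to $B$, its lift misses $\Lambda(B)$.

## 1.3 Proof of Theorem 1.1

The theorem is deduced from an assertion about embedded hypersurfaces.

**Theorem 1.2** *If $\Sigma^k\hat v=0$, there is a smooth family of co-oriented embedded hypersurfaces $H_t$, $t\in[0,1]$, transversal to $B$, with $H_0=H(0)$ and $H_1=H(1)$. Outside a fixed compact set, $H_t$ coincides with $H(\tau(t))$, where $\tau:[0,1]\to[0,1]$ is smooth, $\tau(0)=0$ and $\tau(1)=1$.*

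*Proof of Theorem 1.1.* Choose $L$ so large that the open set $O=\{|w|<L,\ |y|<L\}$ contains the compact set of Theorem 1.2 and all points with $|w|\le1$, $|y|\le\max|v|+\varepsilon$.

We first turn the conormal of a point into a hyperboloid. For small $\delta>0$ take a smooth function $\rho$ on $[-1,1]$ such that $\rho(\sigma)=\sqrt\sigma$ for $\sigma\ge\delta$ and $\rho'(\sigma)\ge1/(2\sqrt\delta)$ for $\sigma\le\delta$. Put
$$h(\theta)=\varepsilon|\theta|\rho(\sigma),\qquad \sigma=Q(\theta)/|\theta|^2 .$$
For $\sigma\ge\delta$ we have $h=\varepsilon\sqrt{Q(\theta)}$. On these directions $\nabla h$ parametrizes the part $|y|\le\varepsilon/\sqrt\delta$ of the quadric $Q(y)=\varepsilon^2$, and $\theta$ is its positive conormal. In general,
$$|\nabla h|^2=\varepsilon^2\left(\rho^2+4(1-\sigma^2)\rho'^2\right).$$
For $-\frac12\le\sigma\le\delta$ the second term in the bracket is at least $3/(4\delta)$. For $\sigma\le-\frac12$ we have $\rho\le\sqrt\delta-1/(4\sqrt\delta)$. We can therefore fix $\delta$ so small that
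$$|\nabla h|>L+\max|v|+2\quad\text{for }\sigma\le\delta. \tag{1}$$

Let $0\le\kappa(w)\le1$ be a compactly supported function equal to $1$ for $|w|\le L+1$. Put
$$\Lambda_{\tau,s}=\Psi_\phi\,\Lambda(A_r(0)),\qquad \phi=\tau\langle v(w),\theta\rangle+s\kappa(w)h(\theta).$$
These Legendrian submanifolds are embedded and coincide outside a compact set. We follow the path
$$(\tau,s):\quad(0,0)\to(0,1)\to(1,1)\to(1,0),$$
which leads from $\Lambda(A_r(0))$ to $\Lambda(A_r(v))$.

Suppose first that $r=0$. At a point of $\Lambda(B)$ the $u^\pm$-components of $\theta$ vanish. For such $\theta$ we have $\nabla h=\varepsilon\theta/|\theta|$. So a point of $\Lambda_{\tau,s}\cap\Lambda(B)$ must satisfy
$$u^\pm=0,\qquad |z-\tau v(w)|\le\varepsilon,\qquad z\in B_0 .$$
This is impossible if $\tau\in\{0,1\}$ or $|w|\ge1$. Hence intersections occur only on the middle segment of the path, and only over $O$.

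On the middle segment, by (1), the part of $\Lambda_{\tau,1}$ over $O$ is exactly the lift of $H(\tau)\cap O$. Put $\tau=\tau(t)$ and replace this part by the lift of $H_t\cap O$. The result is an embedded Legendrian submanifold that depends smoothly on $t$ and misses $\Lambda(B)$. For $t=0,1$ nothing is changed. This gives the required isotopy.

Now let $r>0$ be small. By compactness, intersections with $\Lambda(B)$ still occur only on the middle segment and over $O$. Let $\theta'$ be the projection of $\theta$ to the hyperplane containing $\Pi_r$. It vanishes only in two directions, both with $\sigma=-1$. Away from these directions $\Lambda(A_r(0))$ consists of the two sheets $y=\pm r\theta'/|\theta'|$.

It follows from (1) that the part of $\Lambda_{\tau,1}$ over $O$ is the lift of two hypersurfaces close to $H(\tau)$. Their displacements from $H(\tau)$ have scalar products $\pm r|\theta'|$ with $\theta$. So they are the normal graphs of a positive and of a negative function on $H(\tau)$, and these functions tend to zero in $C^1$ as $r\to0$.

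We may assume that $H_t$ is independent of $t$ near $t=0$ and near $t=1$. Using a partition of unity, choose a $C^1$-small positive and a $C^1$-small negative function on $H_t\cap O$. We take them to agree with the given functions near $\partial O$ and for $t=0,1$. Their normal graphs are disjoint embedded hypersurfaces transversal to $B$. Replacing the two sheets over $O$ by the lifts of these graphs, we obtain the isotopy. □

## 1.4 Proof of Theorem 1.2

Let $D^p$ be the ball $|w|\le2$. Take a smooth radial function $\mu(w)\ge0$ that vanishes outside $D^p$ and exceeds $\varepsilon^2$ for $|w|\le1$. We require that its only critical point with $\mu>0$ be a non-degenerate maximum at $w=0$.

Let $D^k$ be the ball $|u^-|\le R_0$, with boundary $S^{k-1}$. In the subspace $u^+=0$ consider the discs
$$\Delta_t=\{(w,\,tv(w),\,u^-):\ w\in D^p,\ u^-\in D^k\},\qquad t=0,1 .$$
By Lemma 1.3 below, there is a compact set $Z\subset X_0$ such that these discs are homotopic in $D^p\times Z\times D^k$, with the boundary remaining in
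$$S=(D^p\times Z\times S^{k-1})\cup(\partial D^p\times\{0\}\times D^k).$$
The set $Z$ does not depend on $R_0$. We choose $R_0$ so large that $R_0^2>\mu(0)+|z-tv(w)|^2$ for all $z\in Z$, all $w$ and all $t\in[0,1]$.

*Step 1: cutting off at infinity.* For $R>R_0$ let $0\le\chi(u^-)\le1$ equal $1$ for $|u^-|\le R$ and $0$ for $|u^-|\ge2R$, with $|d\chi|\le2/R$. Consider the functions
$$G=Q\big(y-c\,v(w)\big)-\varepsilon^2+s\,\mu(w)\chi,\qquad c=t\chi+\tau(1-\chi),\qquad s,t,\tau\in[0,1].$$
On the level $G=0$ we have
$$|z-cv|^2+|u^+|^2\le\varepsilon^2+|u^-|^2. \tag{2}$$
Hence on this level $\partial G/\partial u^-$ differs from $-2u^-$ by a vector that is bounded independently of $R$ and vanishes for $|u^-|\le R$.

Fix $R$ large. Then on the level $G=0$ the derivative of $G$ in $(u^+,u^-)$ vanishes only at $u^\pm=0$. Since $B$ is invariant under translations in $u^\pm$, the level is smooth and transversal to $B$ at all other points. At $u^\pm=0$ its equation is
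$$|z-tv(w)|^2=\varepsilon^2-s\mu(w). \tag{3}$$
Equation (3) has no solutions with $z\in B_0$ if $t\in\{0,1\}$. It also has none if $s=1$, because $v(w)=0$ wherever $\mu(w)\le\varepsilon^2$.

The level is singular only for $s=s_0=\varepsilon^2/\mu(0)<1$. It then has a single singular point, at $w=0$, $y=tv(0)$. This is a non-degenerate critical point of $G$ of index $p+k$.

Take $s=0$, $t=1$, and let $\tau$ vary from $0$ to $1$. We obtain hypersurfaces transversal to $B$. By (2) they coincide with $H(\tau)$ outside a compact set, and the last of them is $H(1)$. It remains to connect the first of them to $H(0)$ by a compactly supported isotopy preserving $B$.

*Step 2: comparison of two handles.* From now on $\tau=0$. Denote the domain $\{G\le0\}$ by $P(s,t)$. By (2) all these domains coincide outside a compact set. By the choice of $R_0$ they all contain $S$. We must show that $P(0,0)$ and $P(0,1)$ are *equivalent*, that is, related by a compactly supported isotopy preserving $B$.

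A path of our domains whose boundaries are smooth and transversal to $B$ is induced by such an isotopy. Fix $s_1$ slightly greater than $s_0$, and let $t\in\{0,1\}$. As $s$ decreases from $s_1$ to $0$, the boundary passes through one critical point. So $P(0,t)$ is equivalent to $P(s_1,t)$ with one handle of index $p+k$ attached. The core of this handle is the disc
$$\Delta_t\setminus\operatorname{int}P(s_1,t)=\{|u^-|^2\le s_1\mu(w)-\varepsilon^2\}\subset\Delta_t ,$$
which misses $B$. As a map into the pair $(\mathbf R^N\setminus B,\ P(s_1,t)\setminus B)$, the core is homotopic to $\Delta_t$.

By Step 1, the path
$$(s,t):\quad(s_1,1)\to(1,1)\to(1,0)\to(s_1,0)$$
gives an equivalence of $P(s_1,1)$ with $P=P(s_1,0)$. Transport the handle for $t=1$ by this equivalence. The boundary of $\Delta_1$ lies in $S$, and therefore in all the intermediate domains. So the transported core is homotopic to $\Delta_1$ as a map into $(\mathbf R^N\setminus B,\ P\setminus B)$.

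The discs $\Delta_0$ and $\Delta_1$ are homotopic in this pair. Hence both $P(0,0)$ and $P(0,1)$ are equivalent to $P$ with one handle, and the two cores are homotopic. By Lemma 1.4 the cores are isotopic. A handle is a tubular neighbourhood of its core, so the two domains are equivalent. □

**Lemma 1.3** *Let $T=D^p\times X_0\times D^k$ and $S'=(D^p\times X_0\times S^{k-1})\cup(\partial D^p\times\{0\}\times D^k)$. If $\Sigma^k\hat v=0$, then the maps $(w,u)\mapsto(w,tv(w),u)$, $t=0,1$, from $(D^p\times D^k,\partial)$ to $(T,S')$ are homotopic as maps of pairs.*

*Proof:* The projection $T\to X_0$ is a homotopy equivalence. So it suffices to compare the corresponding maps of the sphere $\partial(D^p\times D^k)$ into the homotopy fibre $\Phi$ of $S'\to X_0$. Let $\mathcal P$ be the space of paths in $X_0$ ending at $0$. Then
$$\Phi=(D^p\times\mathcal P\times S^{k-1})\cup(S^{p-1}\times\Omega X_0\times D^k).$$
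Since $D^p\times\mathcal P$ is contractible,
$$\Phi\simeq(S^{p-1}\times\Omega X_0)*S^{k-1}\simeq\Sigma^k(S^{p-1}\times\Omega X_0).$$

Fix $w_0\in\partial D^p$, and let $\ell(w)\in\mathcal P$ be the restriction of $v$ to the segment from $w$ to $w_0$. For $t=1$ the map of the sphere into $\Phi$ is $(w,u)\mapsto(w,\ell(w),u)$. The restriction of $\ell$ to $S^{p-1}$ represents $\hat v$, up to sign. So this map is the $k$-fold suspension of
$$(\mathrm{id},\pm\hat v):S^{p-1}\to S^{p-1}\times\Omega X_0 .$$
For $t=0$ we get the suspension of $(\mathrm{id},0)$. The difference of the two classes is the image of $\pm\Sigma^k\hat v=0$. □

**Lemma 1.4** *Let $P=\{|u^+|^2+g(w,z,u^-)\le0\}$ be a domain with smooth boundary. Take two $(p+k)$-discs embedded in $C=\mathbf R^N\setminus(B\cup\operatorname{int}P)$ and meeting $\partial P$ transversally, exactly along their boundaries. If they are homotopic as maps into $(\mathbf R^N\setminus B,\ P\setminus B)$, then one is taken to the other by a compactly supported isotopy of $\mathbf R^N\setminus B$ preserving $P$.*

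*Proof:* Extend both discs slightly into $P$. We may then take the homotopy to be smooth, with the boundaries of the discs in the interior of $P$. Its dimension is $p+k+1<j$. So after an arbitrarily small translation in $u^+$ it misses the subspace $u^+=0$. This translation changes the discs only by an isotopy.

Now push every point of $P\cap\{u^+\ne0\}$ radially in $u^+$ until it reaches $\partial P$. This is a continuous retraction, and it preserves $z$. Hence the discs are homotopic as maps into $(C,\partial C)$. Since $N\ge2(p+k)+2$, a generic such homotopy is an isotopy. It extends to an ambient one. □

# 2 Knots with the same conormal

**Theorem 2.1** *For every $n\ge28$ there are infinitely many smooth embeddings of the standard sphere $S^n$ in $\mathbf R^{n+2}$ whose conormals are Legendrian isotopic and whose complements are pairwise not homotopy equivalent.*

*Proof:* Put $N=n+2\ge30$. Let $\lambda$ be a generator of $\pi_9(S^3)=\mathbf Z/3$ (see [14]). By Lemma 2.3 below, $\Sigma^3\hat\lambda=0$.

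*Construction.* For $i=1,3,9$, take the boundary of a tubular neighbourhood of the standard sphere $S^{N-1-i}\subset\mathbf R^N$ and remove a small open ball. What remains consists of a *band* $S^{N-1-i}\times D^i$ and a *handle* of index $i$. The complement of the band in $S^N$ is homotopy equivalent to $S^i$. The two push-offs of the sphere $S^i\times\mathrm{pt}$, which runs along the handle, have degrees $1$ and $0$ in this complement.

Reroute the handle so that it passes once more around the band. We obtain a hypersurface $V_i$, diffeomorphic to the previous one, for which the degrees are $2$ and $1$. Place $V_1,V_3,V_9$ in disjoint balls, and let $V$ be their boundary connected sum. Its boundary $K_0$ is diffeomorphic to $S^n$.

Let $Y$ be the complement in $S^N$ of the boundary connected sum of the three bands. Then $Y\simeq S^1\vee S^3\vee S^9$. Denote the three generators by $a,x,x'$, and put $\xi=x\circ\lambda\in\pi_9(Y)$. The cores of the handles have dimension at most $9$, so the inclusion $S^N\setminus V\to Y$ is $(N-10)$-connected.

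Near a point of the band of $V_3$ choose a chart as in §1, with $p=9$, $d=4$, $k=3$ and $j=N-16\ge14$. We choose it so that the band is $\{z\in D^3\}$, where $D^3\subset\mathbf R^4\setminus0$ is a flat disc. By an isotopy of $V$, drag a thin piece of the handle of $V_9$ along an arc into this chart. We arrange that it becomes the product of $\mathbf R^9$ with the flat ball bounded by $\Pi_r$, where $r$ is as small as we please. In the chart the knot is then $B\cup A_r(0)$, with $B_0=\partial D^3$.

Let $v$ represent $\pm\lambda$ in $\mathbf R^4\setminus D^3\simeq S^3$. By Theorem 1.1 the winding by $v$ preserves the Legendrian isotopy class of the conormal of the knot. The new knot bounds a new embedding of $V$, in which only the handle of $V_9$ has moved. In $\pi_9(Y)$, the class $\pm g\xi$ is added to both push-offs along this handle. Here $g\in\pi_1(Y)$ is determined by the arc, and we can prescribe it.

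For $m\ge1$ perform two such windings, in disjoint charts, that add $a^m\xi$ and $-\xi$. Denote the resulting knot by $K_m$. All the conormals $\Lambda(K_m)$ are Legendrian isotopic to $\Lambda(K_0)$.

*The complements.* Up to homotopy, $X_m=S^N\setminus K_m$ is obtained from $S^N\setminus V$ by attaching $V\times[0,1]$ along the two push-offs. The hypersurface $V$ is homotopy equivalent to a wedge of $S^1$, $S^3$, $S^9$ and three spheres of dimension at least $N-10\ge20$.

Let $t$ be the meridian of the knot. Apart from cells of dimension greater than $11$, the space $X_m$ is thus obtained from $S^1_t\vee S^1_a\vee S^3_x\vee S^9_{x'}$ by attaching cells of dimensions $2$, $4$ and $10$. The attaching maps are
$$ta^2t^{-1}a^{-1},\qquad (2t-1)x,\qquad (2t-1)x'+(t-1)(a^m-1)\xi .$$
In particular, the fundamental group is $\pi=\langle a,t\mid ta^2t^{-1}=a\rangle$.

Let $X'$ be the subcomplex formed by the cells of dimension at most $4$, and put $\Gamma=\pi_9(X')$. The universal cover of $X'$ is $2$-connected, so $\pi_9(X'\vee S^9)=\Gamma\oplus\mathbf Z[\pi]x'$. Consequently,
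$$\pi_9(X_m)=\big(\Gamma\oplus\mathbf Z[\pi]x'\big)\big/\ \mathbf Z[\pi]\big((2t-1)x'+(t-1)(a^m-1)\xi\big). \tag{4}$$
The ring $\mathbf Z[\pi]$ is a free right $\mathbf Z[t^{\pm1}]$-module, so right multiplication by $2t-1$ is injective. Hence $\Gamma$ embeds in $\pi_9(X_m)$. It is exactly the kernel of the Hurewicz homomorphism of the universal cover in degree $9$.

*An invariant.* Let $\nu(X_m)$ be the least dimension of an $\mathbf F_3[\pi]$-module $E$ for which some $\pi$-homomorphism $f:\Gamma\to E$ does not extend to $\pi_9(X_m)$. By the description of $\Gamma$ just given, $\nu$ is a homotopy invariant. It is not affected by the removal of the point $\infty$.

Modulo $3$ we have $2t-1=-(t+1)$. So, by (4), $f$ extends if and only if
$$(t-1)(a^m-1)f(\xi)\in(t+1)E. \tag{5}$$
If $m$ is divisible by the order of $GL_D(\mathbf F_3)$, then $a^m$ acts trivially on every module of dimension at most $D$. In that case $\nu(X_m)>D$.

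On the other hand, $\nu(X_m)$ is finite for every $m\ge1$. To see this, choose an odd $l$ not dividing $m$. Let $E$ have a basis $e_i$, $i\in\mathbf Z/l$, with
$$ae_i=e_{i+1},\qquad te_{2i}=-e_i .$$
These formulas respect the relation in $\pi$. Since $te_0=-e_0$, Lemma 2.4 gives a homomorphism $f$ with $f(\xi)=e_0$. The coefficient of $e_0$ vanishes on $(t+1)E$. For the vector $(t-1)(e_m-e_0)$ this coefficient equals $2$. Thus (5) fails.

So $\nu(X_m)$ takes infinitely many values. □

**Corollary 2.2** *For $n\ge28$ there are infinitely many embedded hypersurfaces $S^n\times S^1\subset\mathbf R^{n+2}$, with pairwise not homotopy equivalent exteriors, that can be deformed into one another without dangerous self-tangencies.*

*Proof:* Take the outward co-oriented boundaries of tubular neighbourhoods of these knots. Their lifts are small shifts of the conormals of the knots. □

**Lemma 2.3** *The class $\Sigma^3\hat\lambda\in\pi_{11}(\Sigma^3\Omega S^3)$ is zero.*

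*Proof:* By the James splitting, $\Sigma^3\Omega S^3\simeq S^5\vee S^7\vee S^9\vee S^{11}\vee\cdots$. By Hilton's theorem (see [16] for both results), $\pi_{11}$ of this wedge is
$$\pi_{11}(S^5)\oplus\pi_{11}(S^7)\oplus\pi_{11}(S^9)\oplus\pi_{11}(S^{11})\oplus\mathbf Z[\iota_5,\iota_7].$$
By [14] this is $\mathbf Z/2\oplus0\oplus\mathbf Z/2\oplus\mathbf Z\oplus\mathbf Z$. The group has no elements of order $3$. □

**Lemma 2.4** *Let $E$ be an $\mathbf F_3[\pi]$-module, and let $e\in E$ satisfy $te=-e$. Then there is a $\pi$-homomorphism $f:\Gamma\to E$ with $f(\xi)=e$.*

*Proof:* The complex $X'$ is the union, along the circle $S^1_t$, of its $2$-skeleton and of $(S^1_t\vee S^3_x)\cup e^4$. The $2$-skeleton is aspherical, because it is a circle with a cylinder attached along two covering maps.

The universal cover of the second piece is the infinite telescope $S^3[1/2]$ of self-maps of $S^3$ of degree two. Since $S^3$ is a group, a self-map of degree two acts on its homotopy groups as multiplication by $2$. Hence $\pi_9(S^3[1/2])=\mathbf Z/3$, generated by $\xi$. The relation $2tx=x$ gives $2t\xi=\xi$, that is, $t\xi=-\xi$.

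In the universal cover of $X'$, collapse the contractible preimage of the $2$-skeleton. We obtain a wedge of copies of $S^3[1/2]$ indexed by $\pi/\langle t\rangle$. The projections to the summands define a $\pi$-homomorphism from $\Gamma$ to the module induced from $\mathbf Z/3$, with $t$ acting as $-1$. This homomorphism takes $\xi$ to the canonical generator, and the generator can be sent to $e$. □

# 3 Classification of conormals of spheres in the complement of a submanifold

For a connected space $X$ and $p\ge2$, consider the homomorphism
$$\gamma:\ \pi_p(X)=\pi_{p-1}(\Omega X)\longrightarrow\pi^s_{p-1}(\Omega X),$$
where $\pi^s$ denotes reduced stable homotopy.

**Theorem 3.1** *Let $p\ge2$ and $N\ge6p+7$. Let $B\subset\mathbf R^N$ be a closed submanifold, and let $X$ be a simply connected component of its complement. Let $A_0,A_1\subset X$ be the images of smooth embeddings of $S^p$ representing $\alpha_0,\alpha_1\in\pi_p(X)$. Then $\Lambda(A_0)$ and $\Lambda(A_1)$ are Legendrian isotopic in the complement of $\Lambda(B)$ if and only if $\gamma(\alpha_0)=\pm\gamma(\alpha_1)$.*

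*Proof of sufficiency.* After changing an orientation, we may assume that $\alpha=\alpha_1-\alpha_0$ lies in the kernel of $\gamma$. The group $\pi^s_{p-1}(\Omega X)$ depends only on the $(p+1)$-skeleton of $X$. So there are a finite connected complex $Z$ of dimension at most $p+1$, a map $Z\to X$, and a class $\beta\in\pi_p(Z)$ that maps to $\alpha$ and satisfies $\gamma(\beta)=0$.

Put $d=2p+3$ and embed $Z$ in the interior of a $d$-dimensional ball. Extend the map $Z\to X\subset\mathbf R^N$ over the ball. Since $N\ge2d+1$, the extension can be approximated by a smooth embedding that is transversal to $B$ and misses $A_0$.

By an isotopy in $X$, make $A_0$ meet the ball orthogonally at one point, the base point of $Z$. A thin tubular neighbourhood of the open ball is then a chart as in §1. In it $B=\{z\in B_0\}$, the sphere $A_0$ is $\{y=0\}$, and $Z\subset X_0$.

Let $v$ represent $\beta$ in $X_0$, and take $k=p+1$. The space $\Sigma^k\Omega X_0$ is $p$-connected, so its group $\pi_{2p}$ is stable by the Freudenthal theorem. Hence $\Sigma^k\hat v=0$. Moreover,
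$$j=N-4p-4\ge p+k+2 .$$
Theorem 1.1 with $r=0$ now connects $\Lambda(A_0)$, in the complement of $\Lambda(B)$, to the conormal of a sphere representing $\alpha_0+\alpha=\alpha_1$. By general position this sphere is smoothly isotopic to $A_1$ in $X$.

*Proof of necessity.* We regard $\mathbf R^N$ as $S^N\setminus\infty$. Let $U_0,U_1$ be thin closed tubular neighbourhoods of $A_0,A_1$. The outward co-oriented hypersurfaces $\partial U_0$ and $\partial U_1$ are joined by a Legendrian isotopy $\Lambda_t$ in the complement of $\Lambda(B)$.

Replace $X$ by the corresponding component of the complement in $S^N$ of an open tubular neighbourhood of $B$. This does not change the homotopy groups in question. We take the neighbourhood so thin that no point of any $\Lambda_t$ is conormal to $\partial X$.

Let $G_t$ be the generating families on $S^N\times\mathbf R^l$ given by Lemma 3.2 below. For large $C$ consider the pairs
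$$\mathcal P_t=(\{G_t\le0\},\ \{G_t\le-C\}).$$
Zero is a regular value of $G_t$ and of its restriction to $\partial X\times\mathbf R^l$. So the parts of these pairs lying over $X$ are isotopic. In particular, they are homotopy equivalent over $X$.

Let $R=\Sigma^\infty_+\Omega X$. It is a connective ring spectrum with $\pi_0R=\mathbf Z$. For $Y\subset X$, pull the part of $\mathcal P_t$ over $Y$ back to the path space of $X$, and let $\mathcal M_t(Y)$ be the suspension spectrum of the resulting pair. This is an $R$-module, and
$$\mathcal M_0(X)\simeq\mathcal M_1(X).$$

We compute $\mathcal M_t(X)$ for $t=0,1$, omitting the index $t$. Zero is a critical value of $G$ along a fibre only over $\partial U$. So $\mathcal P$ is a fibration of pairs over the interior of $U$, and also over the complement of $U$. The complement is connected and contains $\infty$. Over $\infty$ the only critical value is positive, so the fibres over the complement of $U$ are homotopically trivial pairs.

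Let $U^-\subset U\subset U^+$ be slightly smaller and slightly larger tubular neighbourhoods. By the Mayer–Vietoris property, $\mathcal M(X)\simeq\mathcal M(U^+)$.

Let $\varrho$ be the distance from $A$. Over $U^+\setminus U^-$, at the points of $\{G=0\}$ where $dG$ and $d\varrho$ are proportional, $dG$ is a positive multiple of $d\varrho$. This is the condition on the co-orientation. Hence there is a vector field that decreases $\varrho$, points into $\{G\le0\}$ along its boundary, and preserves $\{G\le-C\}$. Its flow shows that $\mathcal M(U^+)\simeq\mathcal M(U^-)$.

At the level zero, the Legendrian manifold generated by $G$ projects to $S^N$ by a local diffeomorphism. Indeed, its zero level projects diffeomorphically onto $\partial U$. A tangent vector transversal to the zero level projects, by the Legendrian condition, to a vector transversal to $\partial U$. Consequently, when we cross $\partial U$, exactly one non-degenerate critical point on the fibre crosses the zero level. The fibre of $\mathcal P$ over $U^-$ is therefore stably a sphere.

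Thus $\mathcal M(X)$ is the Thom spectrum of a family of free $R$-modules of rank one over $U^-\simeq S^p$. The clutching function of this family is the product of two maps $S^{p-1}\to GL_1R$. One is the adjoint of $\alpha$. The other is the clutching function of a stable spherical fibration. Hence, up to a shift, $\mathcal M_t(X)$ is the cofibre of the map $\Sigma^{p-1}R\to R$ given by
$$\gamma(\alpha_t)+c_t\ \in\ \pi_{p-1}R=\pi^s_{p-1}(\Omega X)\oplus\pi^s_{p-1}(S^0),$$
where $c_t$ lies in the second summand.

By Lemma 3.3 the elements for $t=0$ and $t=1$ agree up to sign. Projecting to the first summand gives $\gamma(\alpha_0)=\pm\gamma(\alpha_1)$. □

**Remark.** The proof of sufficiency does not need $X$ to be simply connected.

The next lemma is a known consequence of the Chekanov theorem (compare [7], [8]).

**Lemma 3.2** *Let $\Lambda_t\subset ST^*\mathbf R^N$ be a Legendrian isotopy starting at the outward co-oriented boundary of a compact domain $U$. Then there is a smooth family $G_t:S^N\times\mathbf R^l\to\mathbf R$ of generating families, quadratic at infinity, whose Legendrian manifolds $L_t\subset J^1S^N$ have the following properties.*

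*(a) $L_t$ is transversal to the zero level of the value coordinate. The intersection contains no zero covector and projects diffeomorphically onto $\Lambda_t$.*

*(b) Near $\infty$, $L_t$ is the 1-jet of a positive function.*

*Proof:* Let $(q,\eta,c)$ denote the point, the covector and the value in $J^1S^N$. Take a function $g$ on $S^N$ with regular zero level and $\{g\le0\}=U$. Extend $\Lambda_t$ to a contact isotopy. Its Hamiltonian $k_t(q,\eta)$ is homogeneous of degree one in $\eta$, and we can make it vanish near $q=\infty$.

Let $b$ be a smooth function equal to $0$ near $0$ and to $1$ near $+\infty$. The contact Hamiltonian $k_t(q,\eta)\,b(|\eta|/|c|)$ is smooth outside $\{\eta=0,\ c=0\}$. It is homogeneous in $(\eta,c)$, so its flow there is complete. The flow preserves the hypersurface $c=0$ and induces the given contact isotopy on it.

The 1-jet $j^1g$ misses $\{\eta=0,\ c=0\}$. Its images $L_t$ under the flow satisfy (a) and (b). Cut the Hamiltonian off outside a compact neighbourhood of these images.

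The Chekanov theorem ([4]; see also [12], §1.4) states that the images of a 1-jet under a compactly supported contact isotopy of $J^1M$, for closed $M$, are defined by a smooth family of generating families quadratic at infinity. This gives $G_t$. □

**Lemma 3.3** *Let $R$ be a connective ring spectrum with $\pi_0R=\mathbf Z$, and let $p\ge2$. Suppose that the cofibres of $\beta,\beta':\Sigma^{p-1}R\to R$ are equivalent $R$-modules up to a shift. Then $\beta=\pm\beta'$.*

*Proof:* The lowest homotopy group of each cofibre is $\pi_0=\mathbf Z$, generated by the bottom cell $R$. So the shift is zero, and the equivalence restricts to $\pm1$ on the bottom cell. It then induces a self-equivalence of the quotient $\Sigma^pR$, which is again $\pm1$. The connecting maps $\Sigma^pR\to\Sigma R$ therefore agree up to sign. □

# 4 Sharpness of the results

Theorem 3.1 locates the dimension at which the conormal stops being a complete invariant of linking.

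**Theorem 4.1** *In the setting of Theorem 3.1, consider spheres up to smooth isotopy in $X$, and their conormals up to Legendrian isotopy in the complement of $\Lambda(B)$.*

*a) If $X$ is $(c-1)$-connected and $p\le2c-2$, the conormal determines the sphere.*

*b) Let $c$ be odd, $c\ne1,3,7$, let $p=2c-1$, and let $B$ be the standard sphere $S^{N-c-1}$. Then there is a sphere that is not null-homotopic in $X$, but whose conormal is isotopic to that of a small unlinked sphere.*

*c) In all cases only finitely many classes of spheres have a given class of conormal.*

*Proof:* By general position, classes of spheres correspond to elements of $\pi_p(X)$ modulo sign. So all three assertions concern the kernel of $\gamma$.

a) The evaluation map $\Sigma\Omega X\to X$ takes $\gamma(\alpha)$ to the stable class of $\alpha$. For $p\le2c-2$ the stable class determines $\alpha$.

b) Here $\pi_p(X)=\pi_{2c-1}(S^c)$. The Whitehead square $[\iota_c,\iota_c]$ has order two, and it is non-zero by [2]. By the James splitting, evaluation maps $\pi^s_{2c-2}(\Omega S^c)$ onto $\pi^s_{2c-1}(S^c)$ with kernel $\mathbf Z$. A Whitehead product is stably trivial, so $\gamma[\iota_c,\iota_c]$ lies in this kernel. Being a torsion element, it is zero.

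c) The rational Hurewicz homomorphism of $\Omega X$ is injective [10]. So the kernel of $\gamma$ is a torsion subgroup of the finitely generated group $\pi_p(X)$. □

**Remark.** Theorem 1.1 with $B_0$ a point of $\mathbf R^4$, together with Lemma 2.3, gives another explicit example. For every $N\ge30$ there is a non-trivial link $S^9\sqcup S^{N-4}\subset\mathbf R^N$ whose conormal is Legendrian isotopic to that of the trivial link.

**Remark.** Any lower bound for the number of diameters that depends only on the Legendrian isotopy class of the conormal takes the same value on all the knots of Theorem 2.1.

We do not claim that the bounds $n\ge28$ and $N\ge6p+7$ are optimal. Whether the conormal determines the complement of a knot $S^n\subset\mathbf R^{n+2}$ for $2\le n\le27$ is not settled here. Our deformations are not symmetric under reversal of the co-orientation, so the question also remains open for deformations without any self-tangencies.
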